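\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathfrak M}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathcal Z}
\newcommand{\U}{\mathcal U}
\newcommand{\El}{\mathcal E}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Mixed norm estimates for $k$-plane transforms]
{Sharp mixed norm estimates for $k$-plane transforms on Euclidean and matrix spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of M.~Christ describes all mixed norm estimates for the
$k$-plane transform on $\R^n$. He proved it for $k\ge n/2$. We prove it for
$k\ge C\log n$, where $C$ is an absolute constant. For the same $k$ and
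every $m$, we find all mixed norm estimates for the matrix $k$-plane
transform on the space of real $n\times m$ matrices. They cover every $p$
for which this transform exists on $L^p$. The main step is an affine
invariant inequality for the largest $k$-dimensional sections of an
arbitrary set.
\end{abstract}

\maketitle

\section{Introduction}

In 1984, M.~Christ [Ch1] studied the inequality
\be\label{main}
\|\hat f\|_{q,r}\equiv
\Big(\int\Big(\int|\hat f(\xi,t)|^r\,dt\Big)^{q/r}d\xi\Big)^{1/q}
\le C\,\|f\|_p .
\ee
Here $\hat f(\xi,t)$ is the integral of $f$ over the $k$-plane
$\{x\in\R^n:\xi'x=t\}$, $\xi$ is an orthonormal $(n-k)$-frame, and
$t\in\R^{n-k}$. He conjectured that (\ref{main}) holds precisely when
\be\label{cond1}
1\le p<\frac nk,\qquad \frac np=k+\frac{n-k}r,\qquad q\le (n-k)p',
\ee
where $1/p+1/p'=1$. Following the work of D.~Oberlin and E.M.~Stein [OS] and
S.W.~Drury [Dr1], [Dr2], he proved (\ref{main}) for $p\le (n+1)/(k+1)$, and in
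the whole range (\ref{cond1}) for $k\ge n/2$. For $k=1$ the conjecture
contains the Kakeya conjecture; partial results in this case can be found in
[Wo2], [LT], [Ob2]. Radial functions are treated in [DNO], and best
constants for $q=r$ are discussed in [Ru].

E.~Ournycheva and B.~Rubin [OR] studied the transform obtained by letting
$x$ and $t$ be matrices with $m$ columns. They extended to it the formula of
B.~Fuglede [Fu] and recorded that it exists on $L^p$ exactly for
$p<(n+m-1)/(k+m-1)$. The quantitative form of this existence theorem is
again (\ref{main}).

We determine when (\ref{main}) holds, for all $m\ge1$ and all
$k\ge C_0\log n$, where $C_0$ is an absolute constant. The answer is
\be\label{cond}
1\le p<\frac{n+m-1}{k+m-1},\qquad \frac np=k+\frac{n-k}r,\qquad
q\le \frac{(n-k)p'}m
\ee
(Theorem \ref{tmain}). In particular, \emph{Christ's conjecture is true for
$k\ge C_0\log n$}. The proof rests on the inequality
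\be\label{end}
\int_{G_{n,k}}\ \sup_{x\in\R^n}|E\cap(\eta+x)|^n\,d\eta\le C\,|E|^k,
\qquad E\subset\R^n,
\ee
which corresponds to the endpoint $p=n/k$. We establish it for
$C_1\log n\le k\le n/16$ (Theorem \ref{tend}). For $k>n/2$ it goes back to
Drury [Dr3].

By (\ref{end}), a set containing a unit $k$-dimensional ball in every
direction has positive measure. This qualitative fact was proved by
J.M.~Marstrand [Ma] for $(n,k)=(3,2)$, by K.J.~Falconer [Fa] for $k>n/2$, by
J.~Bourgain [Bo] for $2^{k-1}+k\ge n$, and by R.~Oberlin [Ob2] for
$(1+\sqrt2)^{k-1}+k>n$. The maximal estimates in [Bo], [Ob1], [Ob2] are local
and require $p$ to be far above $n/k$. As far as we know, in high dimensions
the full range (\ref{cond1}) has not been obtained previously for any
$k<n/2$. Our restriction on $k$ has the same order as the restriction in the
qualitative problem.

Matrix spaces are used in the proof even when $m=1$. A $k$-dimensional
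parallelepiped in $\R^n$ is given, up to translation, by an $n\times k$
matrix. In Section 3 we bound the measure of the set of matrices whose
parallelepipeds fit into $E$. The starting point is Bourgain's recursion on
$k$, in the X-ray form given to it in [Ob1]. The new observation is that a
near equality in this recursion singles out a linear change of variables,
after which the loss in the recursion can be removed. In Sections 4 and 5 we
pass from full parallelepipeds to arbitrary, possibly very sparse, sections
of $E$. Section 6 contains the mixed norm estimates.

\section{Preliminaries}

Let $\M_{n,m}$ be the space of real $n\times m$ matrices with Lebesgue
measure. We write $x'$ for the transpose of $x$, $|x|$ for its Euclidean
norm, and $[y;X]$ for the matrix with first column $y$ and remaining columns
$X$. The Stiefel manifold $V_{n,n-k}$ and the Grassmann manifold $G_{n,k}$ of
$k$-dimensional subspaces of $\R^n$ carry invariant probability measures.
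For a set $E$, $\chi_E$ is its indicator and $|E|$ is its Lebesgue measure of
the appropriate dimension. The Fourier transform is
$(\F f)(\zeta)=\int e^{-2\pi i x\cdot\zeta}f(x)\,dx$. The letters $C,c$
denote positive constants which may change from line to line and depend only
on the dimensions and the exponents.

For $\xi\in V_{n,n-k}$, let $v$ be an orthonormal $k$-frame orthogonal to
$\xi$. The matrix $k$-plane transform is
\[
\hat f(\xi,t)=\int_{\M_{k,m}}f(vu+\xi t)\,du,\qquad t\in\M_{n-k,m}.
\]

\begin{theorem}[{[Ch1]}]\label{tchrist}
Let $m=1$ and suppose that {\rm(\ref{cond1})} holds. Then {\rm(\ref{main})} is
true if $p\le(n+1)/(k+1)$, and also if $k\ge n/2$.
\end{theorem}

The next formula follows from the polar decomposition [OR, Lemma 2.2] in
$\M_{n,k}$ and in $\M_{k,k}$.

\begin{lemma}\label{lpolar}
Let $v_\eta$ be any orthonormal frame spanning $\eta\in G_{n,k}$. For Borel
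functions $F\ge0$,
\[
\int_{\M_{n,k}}F(Y)\,dY=c\int_{G_{n,k}}d\eta\int_{\M_{k,k}}
F(v_\eta g)\,|\det g|^{n-k}\,dg .
\]
\end{lemma}

\begin{lemma}[Loomis--Whitney inequality; see {[Fi]}]\label{llw}
Let $S$ be a Borel subset of a product of $N\ge2$ Euclidean spaces. Suppose
that the projection omitting the $s$-th factor maps $S$ into a Borel set
$P_s$. Then $|S|^{N-1}\le\prod_s|P_s|$.
\end{lemma}

\begin{lemma}\label{lint}
Let $0<\theta<1$, $r=1/(1-\theta)$, $\Lambda>1$. If
\[
\|u_i\|_1\le\Lambda^{i\theta}\alpha_i,\qquad
\|u_i\|_\infty\le\Lambda^{-i(1-\theta)}\beta_i,\qquad i\in\mathbb Z,
\]
then
$\|\sum_iu_i\|_r\le C\|\alpha\|_{\ell^r}^{1-\theta}\|\beta\|_{\ell^r}^\theta$.
\end{lemma}

\begin{proof}
Apply the $J$-method for $(L^1,L^\infty)_{\theta,r}=L^r$
[BL, Chapters 3 and 5] to the shifted sequence $u_{i-j}$. It gives the bound
$C(\Lambda^{-j\theta}\|\alpha\|_{\ell^r}+\Lambda^{j(1-\theta)}\|\beta\|_{\ell^r})$.
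Now minimize over $j\in\mathbb Z$.
\end{proof}

\begin{lemma}\label{lpol}
Let $P_1,\dots,P_j$ be polynomials of degree at most $N$ on $\R^l$ with
$|P_i(0)|\ge1$. Then the unit ball contains a cube of side $c$ on which
$|P_i|\ge c$ for all $i$. Here $c$ depends only on $j,N,l$.
\end{lemma}

\begin{proof}
Divide each $P_i$ by the maximum of $|P_i|$ on the unit ball, which is at least
$1$. The normalized polynomials form a compact set, and their product is
never identically zero. Hence there is a point of the ball where the product,
and so every factor, has modulus at least $c$. It remains to note that the
gradients of the normalized polynomials are uniformly bounded.
\end{proof}

\section{Parallelepipeds}

For $t\in\R^n$ and $Y\in\M_{n,l}$, we put
\[
(Af)(t,Y)=\int_{[0,1]^l}f(t+Yw)\,dw ,
\]
with $Af=f$ if $l=0$. Given a Borel set $E\subset\R^n$ of finite measure,
$0<\kappa<1$, and $y\in\R^n$, let
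\[
\tau_{E,\kappa}(Y)=|\{t:(A\chi_E)(t,Y)>\kappa\}|,\qquad
E^y_\kappa=\{t:(A\chi_E)(t,y)>\kappa\}.
\]
Since $(A\chi_E)(\cdot,y)\le\kappa/2+\chi_{E^y_{\kappa/2}}$, we have
\be\label{rec}
(A\chi_E)(t,[y;X])>\kappa\quad\Longrightarrow\quad
(A\chi_{E^y_{\kappa/2}})(t,X)>\kappa/2 .
\ee
If $E$ is open, then $A\chi_E$ is lower semicontinuous by Fatou's lemma. In
this case we define the open set
\[
\Xi_l(E)=\{Y\in\M_{n,l}:\ \sup_t\,(A\chi_E)(t,Y)>3/4\}.
\]
The goal of this section is the bound $|\Xi_l(E)|\le C|E|^l$.

\begin{lemma}\label{ltwo}
We have $|E^y_\kappa|\le|E|/\kappa$ and
$\int_{\R^n}|E^y_\kappa|\,dy\le C\kappa^{-n-2}|E|^2$.
\end{lemma}

\begin{proof}
The first bound is Chebyshev's inequality. Let $t\in E^y_\kappa$. The pairs
$(s_1,s_2)\in[0,1]^2$ for which $t+s_1y\in E$, $t+s_2y\in E$, and
$|s_1-s_2|\ge\kappa/4$, form a set of measure at least $\kappa^2/2$. Integrate
in $t$ and $y$, and note that the map $(t,y)\to(t+s_1y,t+s_2y)$ has Jacobian
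$|s_1-s_2|^n$.
\end{proof}

Set $a_l=l/(2^l-1)$. This sequence is decreasing.

\begin{lemma}\label{lcube}
For $l\ge1$ and $\tau>0$,
\[
|\{Y\in\M_{n,l}:\tau_{E,\kappa}(Y)\ge\tau\}|\le
C\kappa^{-C}\,|E|^l\,(|E|/\tau)^{a_l}.
\]
\end{lemma}

\begin{proof}
Let $\Xi$ be a bounded Borel subset of positive measure of the set on the
left. Let $Y=[y_1\dots y_l]$ be uniformly distributed on $\Xi$, and denote
expectation by $\Ex$. Define
\[
E_0=E,\qquad E_i=(E_{i-1})^{y_i}_{2^{-i}\kappa},
\]
so that $E_i$ depends only on $y_1,\dots,y_i$. By (\ref{rec}),
$|E_l|\ge\tau$. By Lemma \ref{ltwo}, all $|E_i|$ are therefore bounded above
and below, and the numbers $g_i=\Ex\log|E_i|$ are finite.

Let $\pi_i$ be the conditional density of $y_i$ given $y_1,\dots,y_{i-1}$, and
let $H_i=-\Ex\log\pi_i$ be the conditional entropy. It is finite because $Y$
has a bounded density with bounded support, and $\sum_iH_i=\log|\Xi|$.
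Jensen's inequality in $y_i$ and Lemma \ref{ltwo} give
\[
g_i+H_i=\Ex\log\frac{|E_i|}{\pi_i}\le\Ex\log\int|E_i|\,dy_i
\le 2g_{i-1}+\log K,
\]
where $K=C\kappa^{-n-2}\ge1$. Multiplying by $2^{-i}$ and summing, we obtain
\be\label{ent}
2^{-l}\log\tau+\sum_{i=1}^l2^{-i}H_i\le\log|E|+\log K .
\ee
The same holds for every ordering of the columns. Let $\bar H_i$ be the mean of
$H_i$ over all orderings. Conditioning does not increase entropy, so
$\bar H_1\ge\dots\ge\bar H_l$. (This is the argument behind Han's inequality
[CT, Chapter 17].) By Chebyshev's sum inequality,
\[
\sum_i2^{-i}\bar H_i\ge(1-2^{-l})\,l^{-1}\log|\Xi| .
\]
Insert this in the mean of (\ref{ent}), and use $l/(1-2^{-l})=l+a_l$.
\end{proof}

Lemma \ref{lcube} is too weak when $\tau$ is much smaller than $|E|$. The next
lemma, a quantitative version of Bourgain's $L^2$ argument [Bo], says that
this is rare as long as the first column of $Y$ stays in a cube.

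\begin{lemma}\label{lsm}
Let $a=a_{l-1}\le1/(2n)$, let $E$ be open, and let $0<\delta\le1$. The set of
matrices $Y=[y;X]\in\Xi_l(E)$ such that
\[
y\in[-1,1]^n,\qquad \tau_{E,1/2}(Y)<c\,\delta^n
\]
has measure at most $C\delta^{1/2}|E|^{l-1+a}$.
\end{lemma}

\begin{proof}
Let $f_\rho$ be the convolution of $\chi_E$ with
$\rho^{-n}\exp(-\pi|x|^2/\rho^2)$. For $i\ge0$, put
\[
\rho_i=2^{-i}\delta,\qquad u_i=f_{\rho_{i+1}}-f_{\rho_i},\qquad
\kappa_i=\frac1{32(i+1)^{2}} .
\]
Then $|u_i|\le1$, $|\nabla u_i|\le C/\rho_i$, and $\sum\kappa_i<1/16$.

Suppose first that $Y\in\Xi_l(E)$ and
$\sup_t|(Au_i)(t,Y)|\le\kappa_i$ for all $i$. Choose $t_0$ with
$(A\chi_E)(t_0,Y)>3/4$. Since $f_\rho\ge0$ and $f_\rho\to1$ on the open set
$E$, Fatou's lemma gives $(Af_\delta)(t_0,Y)>11/16$. Hence
$(Af_\delta)(t,Y)>10/16$ for $|t-t_0|\le c\delta$. As $f_\rho\to\chi_E$ in
$L^1$, it follows that $(A\chi_E)(t,Y)>9/16$ for almost all such $t$. Thus
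$\tau_{E,1/2}(Y)\ge c\delta^n$.

It remains to estimate the measure of the set $S_i$ of matrices $Y=[y;X]$ with
$y\in[-1,1]^n$ and $\sup_t|(Au_i)(t,Y)|>\kappa_i$. Put
\be\label{psi}
h_y=(Au_i)(\cdot,y),\qquad \psi(s)=\Big(\frac{\sin\pi s}{\pi s}\Big)^2 .
\ee
We have $|\F h_y|^2=\psi(y\cdot\zeta)|\F u_i|^2$. Moreover,
\[
\int_{[-1,1]^n}\psi(y\cdot\zeta)\,dy\le \frac C{|\zeta|},\qquad
|\F u_i|^2\le C\min(1,\rho_i|\zeta|)\,|\F\chi_E|^2 .
\]
By the Plancherel formula, the sets $G_y=\{|h_y|>\kappa_i/4\}$ satisfy
\be\label{Gy}
|G_y|\le C\kappa_i^{-2}|E|,\qquad
\int_{[-1,1]^n}|G_y|\,dy\le C\kappa_i^{-2}\rho_i|E| .
\ee
If $[y;X]\in S_i$, then $(A|h_y|)(t,X)>\kappa_i$ for some $t$. The gradient bound
shows that $(A|h_y|)(\cdot,X)>\kappa_i/2$ on a ball of radius
$c\kappa_i\rho_i$. Since $|h_y|\le1$, this implies
$\tau_{G_y,\kappa_i/4}(X)\ge c(\kappa_i\rho_i)^n$. By Lemma \ref{lcube} for
$l-1$ columns, and by (\ref{Gy}),
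\[
|S_i|\le C\kappa_i^{-C}\rho_i^{-na}\int_{[-1,1]^n}|G_y|^{l-1+a}\,dy
\le C\kappa_i^{-C}\rho_i^{1/2}\,|E|^{l-1+a}.
\]
Summation in $i$ completes the proof.
\end{proof}

The required cube is supplied by the following inverse statement for Lemma
\ref{ltwo}. It is in the spirit of Christ's description of quasiextremals
[Ch2]; for a related use of determinants see [Gr].

\begin{lemma}\label{linv}
Let $|E|=1$ and $0<\eps<1$. Let $\Theta\subset\R^n$ be a Borel set such that
$\eps\le|\Theta|<\infty$ and $|E^y_{1/4}|\ge\eps$ for all $y\in\Theta$. Then
there is $b\in GL(n,\R)$ with
\[
c\,\eps^{n+2}\le|\det b|\le C\eps^{-n-1},\qquad
|\Theta\cap b[-1,1]^n|\ge c\,\eps^{n+2}.
\]
\end{lemma}

\begin{proof}
The measure $d\mu=|\F\chi_E|^2d\zeta$ has total mass $1$ and density at most
$1$. With $\psi$ as in (\ref{psi}),
\[
\int\psi(y\cdot\zeta)\,d\mu(\zeta)=\|(A\chi_E)(\cdot,y)\|_2^2\ge\eps/16,
\qquad y\in\Theta .
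\]
Let $y_0,\dots,y_n$ be independent and uniformly distributed on $\Theta$, and put
\[
J=\int\prod_{i=0}^n\psi(y_i\cdot\zeta)\,d\mu(\zeta).
\]
By Jensen's inequality, $\Ex J\ge(\eps/16)^{n+1}=:2\beta$. Since $J\le1$, we have
$J\ge\beta$ with probability at least $\beta$. On the other hand,
$0\le\psi\le1$ and $\int\psi=1$. Therefore $J\le1/|\Delta|$ for each of the $n+1$
maximal minors $\Delta$ of $[y_0\dots y_n]$.

By symmetry, with probability at least $\beta/(n+1)$ the matrix
$b=[y_1\dots y_n]$ gives the minor of largest modulus and
$0<|\det b|\le1/\beta$. In this event $y_0\in b[-1,1]^n$ by Cramer's rule. By the
Fubini theorem, some such $b$ satisfies
$|\Theta\cap b[-1,1]^n|\ge\beta|\Theta|/(n+1)$. This also gives the lower bound
for $|\det b|$.
\end{proof}

\begin{theorem}\label{tpar}
Suppose that
\be\label{hyp}
a_{l-1}\le\frac1{120\,n^2}.
\ee
Then $|\Xi_l(E)|\le C|E|^l$ for every open set $E\subset\R^n$.
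\end{theorem}

\begin{proof}
Put $a=a_{l-1}$ and note that $l\ge3$. By homogeneity we may assume that
$|E|=1$. On $\Xi_l(E)$ we have $0<\tau_{E,1/2}\le2$. Hence $\Xi_l(E)$ is the
union of the sets
\[
\Xi^R=\{Y\in\Xi_l(E):\ e^{-R}<\tau_{E,1/2}(Y)\le e^{1-R}\},
\qquad R=0,1,\dots .
\]
By Lemma \ref{lcube}, $|\Xi^R|\le Ce^{aR}$. It suffices to show that
$|\Xi^R|\le e^{-aR}$ for all $R$ exceeding a constant depending on $n$ and $l$.
Suppose that $R$ is large and $|\Xi^R|>e^{-aR}$.

Let $F(y)=|\{X:[y;X]\in\Xi^R\}|$ and $E^y=E^y_{1/4}$. By (\ref{rec}), the
matrices $X$ in this definition satisfy $\tau_{E^y,1/4}(X)>e^{-R}$. Since
$|E^y|\le4$, Lemma \ref{lcube} gives
\be\label{Fy}
F(y)\le Ce^{aR}|E^y|^{l-1+a}\le Ce^{aR}|E^y|^2 .
\ee
Thus $F\le Ce^{aR}$ and, by Lemma \ref{ltwo}, $\int F^{1/2}dy\le Ce^{aR/2}$.
Put
\[
\eps=e^{-4aR},\qquad \Theta=\{y:F(y)\ge\eps\}.
\]
The integral of $F$ over the complement of $\Theta$ is at most
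$C\eps^{1/2}e^{aR/2}\le e^{-aR}/2$. Hence $\int_\Theta F\ge e^{-aR}/2$, and
\[
\eps\le c\,e^{-2aR}\le|\Theta|<\infty .
\]
Also, (\ref{Fy}) yields $|E^y|\ge c\,e^{-5aR/2}\ge\eps$ on $\Theta$.

Let $b$ be given by Lemma \ref{linv}, and put $D=|\det b|$. The matrices
$Y\in\Xi^R$ with first column in $b[-1,1]^n$ form a set of measure at least
$c\,\eps^{n+3}$. Now apply Lemma \ref{lsm} to the set $b^{-1}E$, which has
measure $1/D$. It shows that those of these matrices for which
$\tau_{E,1/2}(Y)<cD\delta^n$ have measure at most
\[
D^l\cdot C\delta^{1/2}D^{-(l-1+a)}=C\delta^{1/2}D^{1-a}
\le C\delta^{1/2}\eps^{-n-1}.
\]
Choosing $\delta$ to be a small multiple of $\eps^{4n+8}$, we find $Y\in\Xi^R$
with
\[
\tau_{E,1/2}(Y)\ge cD\delta^n\ge c\,\eps^{4n^2+9n+2}
\ge c\,e^{-60n^2aR}\ge c\,e^{-R/2}.
\]
For large $R$ this contradicts the definition of $\Xi^R$.
\end{proof}

\section{Sparse sections}

In this section and the next we assume that
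\be\label{range}
C_1\log n\le k\le n/16 .
\ee
The absolute constant $C_1$ is chosen so large that $k\ge200$ and that
(\ref{hyp}) holds for all $l\ge\lfloor k/25\rfloor$.

We split $\{1,\dots,k\}$ into blocks $J_1,\dots,J_{25}$, whose sizes $k_s$ equal
$\lfloor k/25\rfloor$ or $\lceil k/25\rceil$, and put
$I_s=\{0,\dots,k\}\setminus J_s$. Let $e_0=0$, and let $e_1,\dots,e_k$ be the
coordinate vectors of $\R^k$. We fix $\eps_0>0$, small in terms of $k$, and then
$c_0>0$, small in terms of $k$ and $\eps_0$. Let $B_i$ be the open ball with
center $e_i$ and radius $c_0$.

When $s$ is fixed, we write $w\in\R^k$ as $(u,v)$, where $v$ consists of the
coordinates in $J_s$ and $u$ of the remaining ones. For $i\in I_s$ we have
$e_i=(u_i,0)$, and the $u_i$ are the vertices of the standard simplex in
$\R^{k-k_s}$. We shall use the planes
\be\label{pl}
v=Zu+z,\qquad Z\in\M_{k_s,k-k_s},\quad z\in\R^{k_s}.
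\ee
For a Borel set $W_i\subset B_i$, $i\in I_s$, put
\[
\varphi_{s,i}(Z,z)=\int\chi_{W_i}(u,Zu+z)\,du .
\]
The next lemma provides full cubes of parallel planes that meet all these
sets. Its point is that the exponent $3$ in (\ref{prod}) does not grow with $k$.

\begin{lemma}\label{lflat}
Let $0<\lambda\le1$, and let $W_i\subset B_i$, $0\le i\le k$, be Borel sets with
$|W_i|\ge\lambda$. There exist Borel sets $\Z_s\subset\{Z:|Z|\le\eps_0\}$ and
numbers $\rho_s\in\{1,\frac12,\frac14,\dots\}$ such that
\be\label{prod}
\prod_s|\Z_s|\ge c\,\lambda^{k+1},\qquad \prod_s\rho_s\ge c\,\lambda^3,
\ee
and the following holds. For each $Z\in\Z_s$ there is a cube
$z_0+[0,\rho_s]^{k_s}$ on which, almost everywhere,
\be\label{rich}
\varphi_{s,i}(Z,z)\ge c_1\lambda\qquad\text{for all } i\in I_s .
\ee
The constant $c_1\in(0,1]$ depends only on $k$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Given $w_i\in B_i$, $0\le i\le k$, let $(Z_s,z_s)$ be the plane
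(\ref{pl}) through the points $w_i$, $i\in I_s$. Consider the smooth map
\[
\Psi:(w_0,\dots,w_k)\to(Z_s,z_s)_{s=1}^{25}.
\]
It vanishes at $(e_0,\dots,e_k)$. Its differential at that point is determined by
the equations
\[
\dot Z_su_i+\dot z_s=(\text{the $J_s$-coordinates of }\dot w_i),\qquad i\in I_s .
\]
Different blocks involve different coordinates, so the differential is onto.
Since $c_0$ is small, it follows that $|\Psi^{-1}(S)|\le C|S|$ for Borel sets
$S$, and that $|Z_s|,|z_s|\le\eps_0$.

Let $\U_s$ be the set of pairs $(Z,z)$ with $|Z|,|z|\le\eps_0$ and
$\varphi_{s,i}(Z,z)\ge c_2\lambda$ for all $i\in I_s$. We claim that, for small
$c_2$, at least half of $\prod_iW_i$ is mapped by $\Psi$ into $\prod_s\U_s$.

Fix $s$ and $i\in I_s$, and fix all points $w_j$ with $j\in I_s\setminus\{i\}$. The
planes (\ref{pl}) through these points are
\[
v=P(u)+\ell(u)\,\omega,\qquad \omega\in\R^{k_s}.
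\]
Here $P$ is an affine map with $P(u_i)=0$, and $\ell$ is the affine function which
vanishes at the $u$-components of the fixed points and equals $1$ at $u_i$. On
$B_i$ we have $1/2\le\ell\le2$, and $\omega$ is bounded. Passing to the variables
$(u,\omega)$, we see that the points $w_i\in W_i$ whose plane satisfies
$\varphi_{s,i}<c_2\lambda$ form a set of measure at most
$Cc_2\lambda\le Cc_2|W_i|$. Summing over $s$ and $i$ proves the claim.

Consequently, $\prod_s|\U_s|\ge c\lambda^{k+1}$. Let $\Z_s^0$ be the set of those $Z$
for which the section of $\U_s$ has positive measure in $z$, and put
$\omega_s=|\Z_s^0|$. Then
\be\label{om}
\prod_s\omega_s\ge c\,\lambda^{k+1}.
\ee

\emph{Step 2.} Fix $s$ and put $j=k-k_s$. The Fourier transform of
$\varphi_{s,i}(Z,\cdot)$ is $(\F\chi_{W_i})(-Z'\zeta,\zeta)$. The image of Lebesgue
measure on $\{|Z|\le1\}$ under the map $Z\to Z'\zeta\in\R^j$ has density at most
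$C|\zeta|^{-j}$. Also, $\varphi_{s,i}$ is bounded and has bounded support in $z$.
By the Plancherel formula,
\[
\int_{|Z|\le1}\|\varphi_{s,i}(Z,\cdot)\|^2_{H^{j/2}(\R^{k_s})}\,dZ\le C .
\]
Let $N=\lceil k/4\rceil$. Since $k_s\le k/8$, we have $N<(j-k_s)/2$, and so $H^{j/2}$
embeds into $C^N$. By Chebyshev's inequality there is a Borel set
$\Z_s\subset\Z_s^0$ with $|\Z_s|\ge\omega_s/2$ such that
\[
\|\varphi_{s,i}(Z,\cdot)\|_{C^N}\le C\omega_s^{-1/2},\qquad Z\in\Z_s,\quad i\in I_s,
\]
after a correction on a null set of $z$.

Given $Z\in\Z_s$, choose $z_*$ at which all the corrected functions are at least
$c_2\lambda$. Let $\rho=\eps_1(\lambda\omega_s^{1/2})^{1/N}$, where $\eps_1$ is small.
On the ball $|z-z_*|\le\rho$ these functions differ from their Taylor polynomials of
degree $N-1$ by at most $C\eps_1^N\lambda$. By Lemma \ref{lpol}, the ball contains a
cube of side $c\rho$ on which all the polynomials have modulus at least $c\lambda$,
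with $c$ independent of $\eps_1$. As $\varphi_{s,i}\ge0$, we get (\ref{rich}) on this
cube, provided that $\eps_1$ is small enough.

Let $\rho_s\le1$ be the largest power of $2$ not exceeding $c\rho$. By (\ref{om}),
\[
\prod_s\rho_s\ge c\,\lambda^{(25+(k+1)/2)/N}\ge c\,\lambda^3 ,
\]
because $(25+(k+1)/2)/N\le2+102/k<3$.
\end{proof}

For an open set $E\subset\R^n$, let $\Omega_\lambda(E)$ be the set of matrices
$Y\in\M_{n,k}$ for which there is $t\in\R^n$ such that
\be\label{Wi}
W_i=\{w\in B_i:\ t+Yw\in E\}
\ee
has measure greater than $\lambda$ for every $i=0,\dots,k$. This set is open.

\begin{theorem}\label{tbroad}
Under the assumption {\rm(\ref{range})},
\[
|\Omega_\lambda(E)|\le C\lambda^{-n/2}|E|^k,\qquad 0<\lambda\le1 .
\]
\end{theorem}

\begin{proof}
By homogeneity we may assume that $|E|=1$. For $X\in\M_{n,k-k_s}$ and $x\in\R^n$, put
\[
\Phi_s(X,x)=\prod_{i\in I_s}\ \int_{|u-u_i|<c_0}\chi_E(x+Xu)\,du .
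\]
If $|\tilde u_i-u_i|<c_0$, the linear map $(X,x)\to(x+X\tilde u_i)_{i\in I_s}$ has
Jacobian bounded away from zero. Therefore $\iint\Phi_s\,dx\,dX\le C$. The function
$\Phi_s$ is lower semicontinuous. Hence the sets
\[
E_s(X)=\{x:\ \Phi_s(X,x)>(c_1\lambda/2)^k\}
\]
are open, and
\be\label{Es}
\int|E_s(X)|\,dX\le C\lambda^{-k}.
\ee

For $Y\in\M_{n,k}$, let $Y_s$ be formed by the columns in $J_s$, and $Y^s$ by the other
columns. Given $\mathbf Z=(Z_s)$ with $|Z_s|\le\eps_0$, put $X_s(Y)=Y^s+Y_sZ_s$. On
the plane $v=Z_su+z$ we have
\[
t+Yw=(t+Y_sz)+X_s(Y)u .
\]
For a vector $\rho=(\rho_s)$ of powers of $2$ with $\rho_s\le1$, define
\[
S(\mathbf Z,\rho)=\{Y:\ \rho_sY_s\in\Xi_{k_s}\big(E_s(X_s(Y))\big)
\text{ for all } s\}.
\]
This condition is open in $(Y,\mathbf Z)$.

Let $Y\in\Omega_\lambda(E)$, and apply Lemma \ref{lflat} to the sets (\ref{Wi}). If
$Z_s\in\Z_s$, then (\ref{rich}) shows that $t+Y_sz\in E_s(X_s(Y))$ for almost all $z$
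in a cube of side $\rho_s$; note that $I_s$ has at most $k$ elements. Thus
$Y\in S(\mathbf Z,\rho)$ for all $\mathbf Z$ in a set of measure at least
$c\lambda^{k+1}$, and for some $\rho$ with $\prod\rho_s\ge c\lambda^3$. There are at
most $C\log^{25}(2/\lambda)\le C/\lambda$ such vectors $\rho$. By the Fubini theorem,
\be\label{red}
|\Omega_\lambda(E)|\le C\lambda^{-k-2}\sup|S(\mathbf Z,\rho)|,
\ee
where the supremum is over all $\mathbf Z$ and these $\rho$.

Fix $\mathbf Z$ and $\rho$, and let $P_s=\{X:|E_s(X)|>\rho_s^{2n}\}$. By (\ref{Es}),
\be\label{Ps}
|P_s|\le C\lambda^{-k}\rho_s^{-2n}.
\ee
The map $Y\to(X_s(Y),Y_s)$ preserves measure. By Theorem \ref{tpar} with $l=k_s$, the
part of $S(\mathbf Z,\rho)$ where $X_s(Y)\notin P_s$ has measure at most
\[
C\int_{X\notin P_s}\rho_s^{-nk_s}|E_s(X)|^{k_s}\,dX
\le C\rho_s^{\,2n(k_s-1)-nk_s}\lambda^{-k}\le C\lambda^{-k}.
\]

It remains to estimate the set where $X_s(Y)\in P_s$ for every $s$. Write
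$X_s(Y)=YM_s$, where $M_s$ is the matrix of the map $u\to(u,Z_su)$. Let $K$ be the
$k\times k$ matrix whose rows with numbers in $J_s$ represent the map
$(u,v)\to v-Z_su$. Then $K$ is close to the identity. The rows of $KM_s$ with numbers
in $J_s$ vanish, and its other rows form a square matrix $L_s$ close to the identity.
Substituting $Y=\tilde YK$, we get $X_s(Y)=\tilde Y^sL_s$. So the condition
$X_s(Y)\in P_s$ confines $\tilde Y^s$ to a set of measure at most $C|P_s|$. By Lemma
\ref{llw} and (\ref{Ps}), the set in question has measure at most
\[
C\prod_{s=1}^{25}|P_s|^{1/24}
\le C\lambda^{-25k/24}\Big(\prod_s\rho_s\Big)^{-n/12}\le C\lambda^{-2k-n/4}.
\]
Now (\ref{red}) gives $|\Omega_\lambda(E)|\le C\lambda^{-3k-2-n/4}$. Finally,
$3k+2\le n/4$ by (\ref{range}).
\end{proof}

\section{The endpoint inequality}

The following lemma brings an arbitrary section into the position required in
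Theorem \ref{tbroad}. It is an affine variant of Wolff's two-ends reduction [Wo1]
and of the broad--narrow dichotomy of Bourgain and Guth [BG]. The constants do not
depend on the diameter of the set.

\begin{lemma}\label{lpos}
Let $F\subset\R^k$ be a bounded Borel set of measure $M>0$. There is an affine map
$\alpha$ of $\R^k$, with Jacobian $D\ge cM$, such that
\[
|\{w:\ |w-e_i|<c_0/2,\ \alpha(w)\in F\}|\ge c\,(M/D)^{3/2},\qquad i=0,\dots,k .
\]
\end{lemma}

\begin{proof}
By an $h$-slab of an ellipsoid $\El$ we mean the image of the $h$-neighborhood of a
hyperplane under an affine map taking the unit ball onto $\El$. Fix $h=h(k)$ so
small that the intersection of $\El$ with any $h$-slab is contained in an ellipsoid
of volume $|\El|/4$. Call $\El$ narrow if it has an $h$-slab $S$ with
\[
|(F\cap\El)\setminus S|\le\tfrac16\,M\,(M/|\El|)^{1/2}.
\]
Start with an ellipsoid $\El_0\supset F$. If $\El_i$ is narrow, let
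$\El_{i+1}\supset\El_i\cap S$ have volume $|\El_i|/4$. Suppose that $|\El_i|\ge M/2$.
Summing a geometric series, we see that the part of $F$ outside $\El_{i+1}$ has
measure at most $2\sqrt2M/6<M/2$. Hence $|\El_{i+1}|\ge M/2$ too. It follows that the
process stops at an ellipsoid $\El$ which is not narrow and satisfies $|\El|\ge M/2$.

Map $\El$ onto the unit ball. The image of $F\cap\El$ has measure at least
$\beta=c(M/|\El|)^{3/2}$ outside the $h$-neighborhood of any hyperplane. Cover the
unit ball by $N$ balls of radius $\eps\le h/2$ centered in it. Call one of them heavy
if it meets this image in measure at least $\beta/(2N)$. The centers of the heavy
balls cannot all lie within $h/2$ of one hyperplane. We can therefore choose such
centers $p_0,\dots,p_k$, each at distance at least $h/2$ from the affine span of the
preceding ones.

The affine map $e_i\to p_i$ and its inverse are Lipschitz, with constants depending
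only on $k$. If $\eps$ is small enough, the preimage of the heavy ball at $p_i$ lies
within distance less than $c_0/2$ of $e_i$. We take $\alpha$ to be the composition of
this map with the map of the unit ball onto $\El$. Its Jacobian is comparable to
$|\El|$.
\end{proof}

\begin{theorem}\label{tend}
If $C_1\log n\le k\le n/16$, then for every open set $E\subset\R^n$,
\[
\int_{G_{n,k}}\ \sup_{x\in\R^n}|E\cap(\eta+x)|^n\,d\eta\le C\,|E|^k .
\]
\end{theorem}

\begin{proof}
By monotone convergence we may assume that $E$ is bounded. For $\nu=0,1,\dots$, let
$\lambda_\nu=c_32^{-3\nu/2}$ with a small constant $c_3$, and put
\[
\Psi_\nu(\eta)=\int_{\M_{k,k}}\chi_{\Omega_{\lambda_\nu}(E)}(v_\eta g)\,
|\det g|^{n-k}\,dg .
\]
By Lemma \ref{lpolar} and Theorem \ref{tbroad},
\be\label{Psi}
\int_{G_{n,k}}\Psi_\nu(\eta)\,d\eta\le C\,2^{3n\nu/4}|E|^k .
\ee

Suppose that $M=|E\cap(\eta+x)|>0$, and apply Lemma \ref{lpos} to this section. It
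gives a parameterization $w\to t+v_\eta g_0w$ of $\eta+x$ with $|\det g_0|=D\ge cM$.
Let $\nu\ge0$ be the least integer with $D\le2^\nu M$. Then $D\ge c\,2^\nu M$.

Let $\mathcal O$ be a fixed neighborhood of the identity matrix, so small that each
$b\in\mathcal O$ satisfies $1/2\le\det b\le2$ and $b^{-1}$ maps the ball
$|w-e_i|<c_0/2$ into $B_i$ for all $i$. Then
$v_\eta g_0b\in\Omega_{\lambda_\nu}(E)$ for all $b\in\mathcal O$. The substitution
$g=g_0b$ gives $\Psi_\nu(\eta)\ge cD^n$. Consequently,
\[
\sup_x|E\cap(\eta+x)|^n\le C\sum_{\nu\ge0}2^{-n\nu}\Psi_\nu(\eta),
\]
and the result follows from (\ref{Psi}).
\end{proof}

\begin{remark}
By outer regularity, Theorem \ref{tend} extends to Borel sets. In particular, if $E$
meets a translate of every $\eta\in G_{n,k}$ in measure at least $\lambda$, then
$|E|\ge c\lambda^{n/k}$. Balls show that the exponent $n/k$ is best possible.
\end{remark}

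\section{Mixed norm estimates}

Put $d=n-k$. For $m=1$, $p>1$, and the largest value of $q$, the exponents in
(\ref{cond1}) can be written as
\be\label{sig}
q=n+\sigma,\qquad p=\frac q{k+\sigma},\qquad r=\frac q\sigma,\qquad \sigma>0 .
\ee
We say that the pair $(n,k)$ is \emph{regular} if (\ref{main}) holds for $m=1$ and all
exponents (\ref{sig}). It suffices to verify (\ref{main}) for nonnegative continuous
functions with compact support. Indeed, one then passes to lower semicontinuous
functions by monotone convergence, and to general functions by majorization.

\begin{lemma}\label{lbase}
If $C_1\log n\le k\le n/16$, then $(n,k)$ is regular.
\end{lemma}

\begin{proof}
Let $\theta=n/q$ and $\Lambda=2^{d/n}$. Then $1/r=1-\theta$ and $1/p=1-\theta d/n$.
Denote by $f^*$ the decreasing rearrangement of $f$. The open sets
$E_i=\{f>f^*(2^i)\}$ satisfy $|E_i|\le2^i$, and
\[
f\le\sum_{i\in\mathbb Z}2^{-i/p}\alpha_i\chi_{E_i},\qquad
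\alpha_i=2^{i/p}f^*(2^{i-1}),\qquad \|\alpha\|_{\ell^p}\le C\|f\|_p .
\]
Put $\mu_i(\xi)=2^{-ik/n}\sup_t\hat\chi_{E_i}(\xi,t)$. By Theorem \ref{tend},
$\|\mu_i\|_n\le C$. For fixed $\xi$, the functions
$u_i=2^{-i/p}\alpha_i\hat\chi_{E_i}(\xi,\cdot)$ satisfy
\[
\|u_i\|_1\le\Lambda^{i\theta}\alpha_i,\qquad
\|u_i\|_\infty\le\Lambda^{-i(1-\theta)}\alpha_i\mu_i(\xi).
\]
Since $p\le r$, Lemma \ref{lint} gives
\[
\|\hat f(\xi,\cdot)\|_r\le C\|\alpha\|_{\ell^p}^{1-\theta}
\Big(\sum_i\alpha_i^p\mu_i(\xi)^p\Big)^{\theta/p}.
\]
Take the $L^q$ norm in $\xi$. As $q\theta=n\ge p$, Minkowski's inequality bounds it by
$C\|\alpha\|_{\ell^p}$.
\end{proof}

\begin{lemma}\label{lmon}
Let $k\ge2$. If $(n-1,k-1)$ is regular, then so is $(n,k)$.
\end{lemma}

\begin{proof}
For a function on $\R^k\times\R^d$, put
\[
(T_kf)(Z,t)=\int_{\R^k}f(w,t+Zw)\,dw,\qquad Z\in\M_{d,k},\quad t\in\R^d .
\]
For the exponents (\ref{sig}), the estimate (\ref{main}) is equivalent to
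$\|T_kf\|_{q,r}\le C\|f\|_p$, where the outer norm is taken over all of $\M_{d,k}$.
Indeed, the matrices with $|Z|\le1$ give a chart of $G_{n,k}$ with Jacobians bounded
above and below, and finitely many rotations of this chart cover $G_{n,k}$. The
restriction $|Z|\le1$ is removed by dilation in $\R^d$, because $k/q+1/r=1/p$.

Fix $\sigma>0$, let $p,q,r$ be given by (\ref{sig}), and put
\[
q_1=q-1,\qquad p_1=\frac{q_1}{k-1+\sigma},\qquad r_1=\frac{q_1}\sigma,\qquad
b=\frac q{k-1+\sigma}.
\]
We first show that, for $g\ge0$ on $\R^{k-1}\times\R^d$,
\be\label{mix}
\|T_{k-1}g\|_{q,r}\le C\|a\|_p,\qquad\text{where } a(w)=\|g(w,\cdot)\|_b .
\ee
Assume that $\|a\|_p=1$. Let $g_0=(a^{p-b}g^b)^{1/p_1}$, with $g_0=0$ where $a=0$. Then
\[
\|g_0\|_{p_1}=1,\qquad g=g_0^{1-1/q}\,(a^p)^{1/q}\quad\text{a.e.}
\]
H\"older's inequality in $w$ gives $T_{k-1}g\le(T_{k-1}g_0)^{1-1/q}$. Hence
$\|T_{k-1}g\|_{q,r}\le\|T_{k-1}g_0\|_{q_1,r_1}^{1-1/q}\le C$ by the hypothesis. This
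proves (\ref{mix}).

Now write $Z=[y;X]$. Then $(T_kf)(Z,t)=(T_{k-1}g_y)(X,t)$, where
\[
g_y(w,z)=\int_\R f(s,w,z+sy)\,ds,\qquad w\in\R^{k-1}.
\]
For fixed $w$, this is the transform $T_1$ of $f(\cdot,w,\cdot)$ on $\R^{d+1}$. The
triple $(p,q,b)$ has the form (\ref{sig}) for the pair $(d+1,1)$, with $\sigma$ replaced
by $k-1+\sigma\ge1$. Thus $p\le(d+2)/2$, and Theorem \ref{tchrist} gives
\[
\Big(\int\|g_y(w,\cdot)\|_b^q\,dy\Big)^{1/q}\le C\|f(\cdot,w,\cdot)\|_p .
\]
It remains to apply (\ref{mix}) to $g_y$, take the $L^q$ norm in $y$, and use
Minkowski's inequality, which is allowed because $q\ge p$.
\end{proof}

We can now prove the principal result.

\begin{theorem}\label{tmain}
There is an absolute constant $C_0$ with the following property. Let
$C_0\log n\le k<n$, $m\ge1$, and $1\le p,q,r\le\infty$. The estimate
\[
\|\hat f\|_{q,r}\le C\|f\|_p,\qquad f\in L^p(\M_{n,m}),
\]
holds if and only if
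\[
1\le p<\frac{n+m-1}{k+m-1},\qquad \frac np=k+\frac{n-k}r,\qquad
q\le\frac{(n-k)p'}m .
\]
\end{theorem}

\begin{proof}
\emph{Necessity.} If $p\ge(n+m-1)/(k+m-1)$, there is $f\in L^p$ with
$\hat f\equiv\infty$; see the example following Theorem 4.4 in [OR], and [So] for $m=1$.
The relation between $p$ and $r$ follows by dilation. Next, let $f$ be the indicator of
the set where the first $k$ rows of $x$ have norm at most $1$ and the last $d$ rows have
norm at most $\delta$. Then $\hat f(\xi,t)\ge c$ for $|t|\le c\delta$ and for $\xi$ in a
set of measure at least $c\delta^{kd}$. Letting $\delta\to0$, we get
$k/q+m/r\ge m/p$. Since $1/p-1/r=k/(dp')$, this means that $q\le dp'/m$.

\emph{Sufficiency for $m=1$.} For any $m$, the case $p=1$ is the Fubini theorem, and by
H\"older's inequality we need only consider the largest $q$. So we must show that $(n,k)$
is regular. For $k\ge n/2$ this is Theorem \ref{tchrist}. Let $k<n/2$, and put
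$C_0=32C_1$ and $k_0=\lceil C_1\log n\rceil$. Then $k_0\le k/16\le d/16$. Hence
$(d+k_0,k_0)$ is regular by Lemma \ref{lbase}. Applying Lemma \ref{lmon} $k-k_0$ times,
we conclude that $(n,k)$ is regular.

\emph{Sufficiency for $m\ge2$.} We use induction on $m$. Let $p>1$, $Q=dp'$, and
$\sigma=Q-(n+m-1)$. The condition on $p$ says that $\sigma>0$, and we have
\[
\frac1p=\frac{k+m-1+\sigma}Q,\qquad \frac1r=\frac{m-1+\sigma}Q,\qquad
\frac1q=\frac mQ .
\]
Put $\theta=(m-1)/Q$, and let $p_0,q_0,r_0$ be the exponents (\ref{sig}) for this
$\sigma$. Then
\be\label{conv}
\frac1p=\frac{1-\theta}{p_0}+\theta,\qquad
\frac1q=\frac{1-\theta}{q_0}+\theta,\qquad
\frac1r=\frac{1-\theta}{r_0}+\theta .
\ee
For $y\in\R^n$, let $f_y(X)=f([y;X])$, $X\in\M_{n,m-1}$, and define
\[
G(y,\xi)=\|\hat f_y(\xi,\cdot)\|_r,\qquad a(y)=\|G(y,\cdot)\|_{1/\theta}.
\]
The exponents $p,1/\theta,r$ are admissible for $m-1$ columns. By the induction
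hypothesis, $\|a\|_p\le C\|f\|_p$. We normalize $f$ so that $\|a\|_p=1$.

For a function $H(y,\xi)\ge0$, let $(TH)(\xi,t_1)$ be the integral of $H(\cdot,\xi)$ over
the $k$-plane $\xi'y=t_1$ in $\R^n$. By Minkowski's inequality,
$\|\hat f(\xi,[t_1;\cdot])\|_r\le(TG)(\xi,t_1)$. Write
\[
G=G_0^{1-\theta}G_1^\theta,\qquad G_0=a^{p/p_0},\qquad G_1=a^p\,(G/a)^{1/\theta},
\]
with $G_1=0$ where $a=0$. The function $G_0$ does not depend on $\xi$, and
$\|G_0\|_{p_0}=1$. Therefore $\|TG_0\|_{q_0,r_0}\le C$ by the case $m=1$. By the Fubini
theorem, $\|TG_1\|_{1,1}=1$. H\"older's inequality and (\ref{conv}) now give
\[
\|\hat f\|_{q,r}\le\|TG\|_{q,r}\le
\|TG_0\|_{q_0,r_0}^{1-\theta}\,\|TG_1\|_{1,1}^{\theta}\le C . \qedhere
\]
\end{proof}

\begin{remark}
We have not tried to make $C_0$ small. The logarithm enters through condition
(\ref{hyp}), and the method gives nothing for fixed $k$ and large $n$. Proving
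(\ref{end}) for $k=o(\log n)$ would improve the order of $k$ in the theorems of Bourgain
and R.~Oberlin quoted in the Introduction. For $n/16<k\le n/2$ we have proved the
estimates (\ref{main}), but not the endpoint inequality (\ref{end}).
\end{remark}

\end{document}
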